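\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\sB}{\mathsf B}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\skw}{skw}

\begin{document}

\begin{center}
{\Large\bf Griffith's theory and crystal cleavage\\ at positive temperature}
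\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a crystal with breakable harmonic bonds in dimension $d\ge2$, in thermal equilibrium at a fixed low temperature. We prove that its macroscopic displacement satisfies a large deviation principle of surface order. The rate function is an anisotropic Griffith functional of linearized elasticity whose stiffness and toughness depend on the temperature. No assumption is made on the geometry of the cracks. For a bar under tension this gives a cleavage law for the free energy. For nearest neighbor bonds and $d\ge3$ we also show that the toughness has conical singularities at the normals of the coordinate planes. Hence, for generic loading directions and low temperature, the macroscopic crack is exactly crystallographic in spite of the thermal fluctuations.
\end{abstract}

\tableofcontents

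\section{Introduction}

Griffith's explanation of brittle fracture \cite{Gr} is thermodynamic: a body breaks when the elastic energy it can release pays for the new surfaces. In the formulation of Francfort and Marigo \cite{FM} this leads to the functional
\begin{equation}\label{griffith}
\int_\Omega \cQ(e(u))\,dx+\int_{J_u}\tau(\xi_u)\,d\Hd ,
\end{equation}
where $e(u)$ is the linearized strain, $J_u$ is the crack and $\xi_u$ is its normal. For a crystal one would like to derive \eqref{griffith} from the microscopic interactions, to identify $\cQ$ and $\tau$, and to explain why cracks follow lattice planes.

There is a substantial theory for ground states. Braides, Lew and Ortiz \cite{BLO} obtained a universal cleavage law for prescribed crack planes. Friedrich and Schmidt removed the restriction on the crack, first for the triangular lattice \cite{FS1} and then for frame indifferent cell energies in every dimension \cite{FS2}. They showed that the minimal energy of a stretched bar is quadratic up to a critical load and constant afterwards, and that a crystallographic crack is optimal. For convergence to functionals of the type \eqref{griffith} see \cite{AFG,FS3}, and for planar evolutions \cite{FSe}.

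In a specimen of $N^d$ particles these results compare energies of order $N^{d-1}$. At a fixed positive temperature, however, the vibrational energy is of order $N^d$ and a positive fraction of the bonds is broken. The thermal strain of a bond is of order one, while the critical strain is of order $N^{-1/2}$. Typical configurations are thus very far from the ground states. Equilibrium fracture has been studied in the physics literature \cite{SWGB,BS}, and rigorously for chains by Jansen, K\"onig, Schmidt and Theil \cite{JKST}. We know of no derivation of \eqref{griffith} from a Gibbs measure at fixed temperature in dimension $d\ge2$.

The purpose of this article is to give such a derivation. We use a lattice of particles which translate and rotate and which are joined by breakable harmonic bonds, as in the beam models of \cite{HHR}. Our main result says that the probability of observing a macroscopic displacement $u$ is $\exp(-\beta N^{d-1}(\cE(u)+o(1)))$, with $\cE$ of the form \eqref{griffith}. The stiffness $\cQ$ is that of the crystal weakened by its equilibrium microcracks. The toughness $\tau$ is a surface free energy. It includes the entropy of the crack and its effect on the phonons, and it does not depend on the crack opening. We deduce the analogue of the cleavage law of \cite{FS2} for the free energy. For nearest neighbor bonds and $d\ge3$ we prove that a small temperature does not tilt the optimal crack at all.

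The outline of the large deviation argument comes from the Wulff construction \cite{Bo,CP}. The main new difficulty is caused by the phonons. As in \cite{BK,Bu}, integrating them out leaves a determinant, which is a long range many body interaction between broken bonds. Here the conductances may vanish and we have no correlation inequality at our disposal. We show that the free energy nevertheless has a density which is local up to a polylogarithmic error per mesoscopic cell. The proof combines the contour dynamics of \cite{FFG}, a spectral representation of the determinant as in \cite{Ly}, and a dimension count for harmonic fields in the spirit of \cite{CM}. The estimate is precise enough to run Dobrushin's argument for rigid interfaces \cite{Do,GG}; for the relation between steps and singularities of the surface tension see \cite{BEF}.

A second difficulty is to show that a jump of $u$ forces an almost complete disconnection of the lattice, although only the symmetric gradient is controlled. In the plane related questions are treated with a piecewise Korn inequality \cite{FSo}. We give a direct argument in all dimensions. It is based on \cite{CCS} and on a count of crack-free chords which resembles the kinematic argument of \cite{CKN}.

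Our bonds are harmonic until they break, and the energy is invariant under infinitesimal rather than finite rotations. The results therefore do not contain the geometrically nonlinear ground state theorem of \cite{FS2}. They concern equilibrium and say nothing about the time it takes to nucleate a crack.

The model and the results are stated in Section 2. Section 3 collects basic facts on contours, Gaussian integrals and functions of bounded deformation. Section 4 contains the locality estimate and the estimates in the elastic and the fracture regime. We prove the large deviation principle in Section 5 and treat cleavage in Section 6.

\section{The model and main results}

\subsection{The discrete model}

Let $d\ge2$ and let $\mathcal R$ be the space of infinitesimal rigid motions of $\R^d$, i.e.\ of affine maps with skew gradient. It has dimension $m=d(d+1)/2$. We put $|r|_x^2=|r(x)|^2+|\nabla r|^2$. All these norms induce the same Lebesgue measure on $\mathcal R$. A \emph{field} $a$ assigns to a site $x\in\Z^d$ the motion $a_x\in\mathcal R$ of the particle at $x$. Its displacement is $a_x(x)$.

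Let $\mathcal V\subset\{-1,0,1\}^d\setminus\{0\}$ contain $\e_1,\dots,\e_d$ and at most one of any two opposite vectors. For $\nu\in\mathcal V$ fix a positive definite quadratic form $q_\nu$ on $\mathcal R$ and a number $b_\nu>0$. The \emph{bonds} are the pairs $e=(x,x+\nu)$, and we say that $e$ is based at $x$. The strain $Da(e)\in\R^m$ is the vector of coordinates of $(a_{x+\nu}-a_x)(x+\cdot)$ in a $q_\nu$-orthonormal basis. For a set $S$ of bonds we write $\|Da\|_S^2=\sum_{e\in S}|Da(e)|^2$ and $b(S)=\sum_{(x,x+\nu)\in S}b_\nu$. A region of $\R^d$ is identified with the graph of the sites and bonds which it contains. Other Bravais lattices $A\Z^d$ reduce to this setting by the substitution $r\mapsto A^Tr(A\,\cdot)$.

Let $\Omega\subset\R^d$ be open, bounded and convex. A configuration consists of a field $a$ on $N\Omega$ and a set $B$ of \emph{broken} bonds in $N\Omega$. Its energy is $E_B(a)+b(B)$, where
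$$E_B(a)=\tfrac12\|Da\|^2_{N\Omega-B}.$$
The components $S$ of $N\Omega-B$ are called fragments. Let $x_S$ be the lexicographically first site of $S$, and let $\pi_N$ be the probability density on $\mathcal R$ proportional to $\exp(-|r|_0^2/2N^3)$. The Gibbs measure at inverse temperature $\beta$ is
\begin{equation}\label{gibbs}
\PP_N(B,da)\ \propto\ e^{-\beta(E_B(a)+b(B))}\prod_S\pi_N(a_{x_S})\prod_x da_x .
\end{equation}

\begin{rem}
The energy does not change when a fragment is moved rigidly, so these modes have to be normalized. Since $\pi_N$ has mass one, it only places the fragments in space. Its choice affects neither the law of $B$ nor that of the strains of the intact bonds.
\end{rem}

The law of $B$ is defined in the same way for any finite subgraph $G$ of the lattice. We denote it by $\mu_G$ and put $\mu_N=\mu_{N\Omega}$.

\subsection{Macroscopic displacement and scaling}

A \emph{cell} is a cube $x+[0,1]^d$ with $x\in\Z^d$. Two bonds are \emph{adjacent} if they lie in a common cell. A \emph{contour} is a finite set of bonds which is connected in this sense, and the contours of a set of bonds are its components. Two contours are \emph{compatible} if they are not adjacent. The \emph{collar} $H(\gamma)$ is the graph formed by the cells containing a bond of $\gamma$, and $\inn\gamma$ is the set of sites which $\gamma$ separates from infinity.

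The interiors of compatible contours are nested or disjoint (Lemma \ref{heal}). Given a compatible family, the \emph{healed} field $\tilde a$ is obtained by replacing $a$, on each maximal interior $\inn\gamma$, by its value at a fixed site of $H(\gamma)\setminus\inn\gamma$. The \emph{interpolation of $a$ off} a set $\Gamma$ of bonds is the function $v$ which vanishes on the cells containing a bond of $\Gamma$, and is multilinear with $v(x)=a_x(x)$ on all other cells.

Given a configuration, we set $a=0$ outside $N\Omega$ and add to $B$ the bonds leaving $N\Omega$. The contours of this set with at most $(\log N)^2$ bonds are called \emph{microcracks}. The union of the others is denoted by $\Gamma(B)$. We heal the microcracks, let $v$ be the interpolation of $\tilde a$ off $\Gamma(B)$, and define
$$u_N(y)=u_N(a)(y)=N^{-1/2}v(Ny),\qquad y\in\Omega .$$
Thus loose particles inside microcracks are disregarded. For given $B$ the map $a\mapsto u_N(a)$ is linear. The scaling is that of \cite{FS2}, in which elastic and surface energy are both of order $N^{d-1}$.

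Since parts of the body may drift away, we work in the space $X$ of measurable maps $\Omega\to\R^d\cup\{\infty\}$. Its metric is the integral of the chordal distance, and it induces convergence in measure. Given $\cQ$ and $\tau$, let $u\in X$ be such that $A=\{u=\infty\}$ has finite perimeter and $u\chi_{\Omega\setminus A}\in GSBD^2(\Omega)$. We put $J(u)=J_{u\chi_{\Omega\setminus A}}\cup(\Omega\cap\partial^*A)$ and
$$\cE(u)=\int_{\Omega\setminus A}\cQ(e(u))\,dx+\int_{J(u)}\tau(\xi_u)\,d\Hd .$$
For all other $u\in X$ we set $\cE(u)=\infty$.

\subsection{Griffith functional and cleavage law}

For a symmetric matrix $F$ let $a^F_x$ be the translation by $Fx$. Let $m_n(F,B)$ be the minimum of $\frac12\sum|D(a^F+\phi)(e)|^2$ over all fields $\phi$ supported in $[1,n-2]^d$, where the sum runs over the bonds $e\notin B$ based in $[0,n)^d$.

Let $Q$ be a cube of side $n$ and center $z$, two faces of which have normal $\xi$. Its \emph{equator} is $Q\cap(z+\xi^\perp)$. A site $x\in Q$ with a bond leaving $Q$ is an upper boundary site if $(x-z)\cdot\xi>0$, and a lower one otherwise. We say that $B$ \emph{splits} $Q$ if no path in $Q-B$ joins a lower to an upper boundary site. We put $\kappa=\frac1{20}$ and $Q^+=\{\dist(\cdot,Q)\le n^{1-\kappa}\}$.

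In all that follows $\beta\ge\beta_0$, where $\beta_0$ depends only on $d$, $\mathcal V$, $q_\nu$ and $b_\nu$.

\begin{theorem}\label{constants}
(i) The spatial averages of local functions of $B$ converge in $\mu_N$-probability to their means under an ergodic translation invariant measure $\mu$, which does not depend on $\Omega$. The limit $\cQ(F)=\lim_n n^{-d}\int m_n(F,B)\,d\mu$ exists and is a positive definite quadratic form.

(ii) For cubes $Q$ with normal $\xi$ and side $n\to\infty$ the limit
$$\tau(\xi)=-\lim\frac1{\beta n^{d-1}}\log\mu_{Q^+}(B\text{ splits }Q)$$
exists. It is even, positive and Lipschitz in $\xi$, and $|\tau(\xi)-\sum_\nu b_\nu|\nu\cdot\xi||\le C\beta^{-1}\log\beta$.
\end{theorem}

With these material constants we can state the main result.

\begin{theorem}\label{main}
The functional $\cE$ has compact sublevel sets in $X$. For every open set $\mathcal O\subset X$ and every closed set $\cA\subset X$,
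$$\liminf_{N\to\infty}\frac{\log\PP_N(u_N\in\mathcal O)}{\beta N^{d-1}}\ge-\inf_{\mathcal O}\cE,\qquad
\limsup_{N\to\infty}\frac{\log\PP_N(u_N\in\cA)}{\beta N^{d-1}}\le-\inf_{\cA}\cE .$$
\end{theorem}

A loading device is described by a closed set $\cA$, for instance by prescribing $u$ on a part of $\Omega$. The theorem shows that the free energy of loading is
\begin{equation}\label{free}
\mathcal F(\cA):=-\lim_{\delta\to0}\lim_{N\to\infty}\frac{\log\PP_N(\dist(u_N,\cA)<\delta)}{\beta N^{d-1}}=\min_{\cA}\cE ,
\end{equation}
where the inner limit may be taken as upper or lower limit. If this value is finite, the conditional laws of $u_N$ concentrate at the minimizers in the same limit.

\begin{theorem}\label{cusp}
Let $d\ge3$, $\mathcal V=\{\e_1,\dots,\e_d\}$ and $b_j=b_{\e_j}$. For all $i$ and all unit vectors $\xi$,
$$\tau(\xi)\ge\tau(\e_i)|\xi_i|+\Big(1-C\frac{\log\beta}\beta\Big)\sum_{j\ne i}b_j|\xi_j| .$$
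\end{theorem}

Finally we consider a bar $\Omega=\omega+(0,l)\zeta$, where $\zeta$ is an arbitrary unit vector and $\omega\subset\zeta^\perp$. Let
$$\alpha_*=\min\{\cQ(F):F\zeta\cdot\zeta=1\},\qquad \tau_*=\min_\xi\frac{\tau(\xi)}{|\xi\cdot\zeta|}.$$
As in \cite{FS2}, we assume that $l$ is so large that a plane with optimal normal can cross the bar without touching its ends. Sliding grips of thickness $\eta$ are described by the set $\cA_\eta$ of all $u$ such that $u(y)\cdot\zeta=\lambda\,y\cdot\zeta$ and $|u(y)|\le C_0$ whenever $y\cdot\zeta\notin(\eta,l-\eta)$. Here $\lambda\ge0$ is the load and $C_0=C_0(\lambda)$ is any sufficiently large constant.

\begin{cor}\label{cleavage}
We have $\lim_{\eta\to0}\mathcal F(\cA_\eta)=\Hd(\omega)\min\{l\alpha_*\lambda^2,\tau_*\}$.

In the setting of Theorem \ref{cusp}, suppose that $j\mapsto b_j/|\zeta_j|$ has a unique minimizer $i$, and let $\beta$ be large depending on $\zeta$. Then $\tau_*$ is attained only at $\pm\e_i$. If $l\alpha_*\lambda^2>\tau_*$ and $u_\eta$ minimizes $\cE$ on $\cA_\eta$, then as $\eta\to0$ the fraction of fibers of the bar which meet $J(u_\eta)$ tends to one, and
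$$\int_{J(u_\eta)}\dist(\xi_{u_\eta},\{\pm\e_i\})\,d\Hd\to0 .$$
\end{cor}

\section{Preliminaries}

The constants $c,C$ do not depend on $\beta$, except in Sections 4.2--5, where they may also depend on $\Omega$. We fix $p\in(\frac{2d}{d+2},2)$.

\subsection{Contours and interpolation}

If $x$ and $y$ are joined by a path $S$ of length $j$, then
\begin{equation}\label{path}
|a_x-a_y|_x\le Cj^{3/2}\|Da\|_S .
\end{equation}
On a cell with corner $x$, the multilinear interpolation $v$ differs from $a_x$ in $W^{1,\infty}$ by at most $C\|Da\|_{\rm cell}$. In particular $|e(v)|\le C\|Da\|_{\rm cell}$. Hence the Korn and trace inequalities show that, for a lattice cube $Q$ of side $L$ and all $a$ in a subspace of codimension $m$,
\begin{equation}\label{korn}
\sum_{x\in Q}|a_x|_x^2+L\sum_{x\in\partial Q}|a_x|_x^2\le CL^2\|Da\|_Q^2 .
\end{equation}

\begin{lemma}\label{heal}
(i) If two sites of $H(\gamma)$ are joined by a lattice path avoiding $\gamma$, then they are joined in $H(\gamma)-\gamma$.

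(ii) For a finite compatible family $\sigma$ the healed field is well defined. We have $D\tilde a(e)\in\{0,Da(e)\}$ if $e$ lies in no contour of $\sigma$, and $\|D\tilde a\|_\gamma\le C|\gamma|^2\|Da\|_{H(\gamma)-\gamma}$ for $\gamma\in\sigma$.
\end{lemma}

\begin{proof}
(i) We argue as in \cite{Ti}. Let $S$ be a component of $H(\gamma)-\gamma$ and let $\gamma'\subset\gamma$ consist of the bonds of $H(\gamma)$ which leave $S$. Then $\gamma'$ meets every cycle contained in a cell an even number of times. These cycles generate all cycles, so $\gamma'$ is the edge boundary of a set $U\subset\Z^d$. As $H(\gamma)$ is connected, we may assume $U\cap H(\gamma)=S$. No path avoiding $\gamma$ leaves $U$.

(ii) For compatible $\gamma,\gamma'$ the collar $H(\gamma)$ contains no bond of $\gamma'$. It therefore either misses $\inn\gamma'$ or lies in it, and in the second case so does $\inn\gamma$. If the two interiors share a site, follow a path from there to its first bond in $\gamma\cup\gamma'$. If this bond is in $\gamma$, say, then $H(\gamma)\subset\inn\gamma'$. So the interiors are nested or disjoint. A bond leaving $\inn\gamma$ belongs to $\gamma$, which gives the claim for bonds outside $\sigma$. If $H(\gamma)$ lies in another interior, then $D\tilde a=0$ on $\gamma$. Otherwise the values of $\tilde a$ at the ends of a bond of $\gamma$ are values of $a$ at two sites of $H(\gamma)\setminus\inn\gamma$. We conclude by (i) and \eqref{path}.
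\end{proof}

By (i), a path between two sites outside $\inn\gamma$ can be led around $\gamma$ without using any new bond of a contour compatible with $\gamma$. Consequently:
\begin{equation}\label{reroute}
\text{if $B$ splits $Q$, so do those of its contours which come within distance $C$ of $\partial Q$.}
\end{equation}

\subsection{Elementary properties of the Gibbs measure}

For a finite graph $G$ with $k$ components let $Z(G)$ be the integral of $\exp(-\frac12\|Da\|_G^2)$ over the fields which vanish at one chosen site of each component. The choice is irrelevant. Put $w(G)=\beta^{mk/2}Z(G)$. Scaling $a$ in \eqref{gibbs} gives
$$\mu_G(B)\propto e^{-\beta b(B)}w(G-B).$$
We use the norm $\|a\|^2=\sum_x|a_x|_x^2$, write $L_G=D^*D$, and let $Y_G$ be the orthogonal projection onto the strains $Da$ on $G$. It is the covariance of $Da$ under the above Gaussian weight.

\begin{lemma}\label{gauss}
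(i) If $G$ has $n$ sites and $e\in G$, then $c\le w(G-e)/w(G)\le C\beta^{m/2}n^C$.

(ii) Let $F$ arise from $G$ by deleting $j$ bonds and let $\Delta=Y_F-Y_G|_F$. Then $0\le\Delta\le1$ and $\operatorname{rank}\Delta\le mj$. The range of $\Delta$ consists of strains $Dv$ with $L_Fv=0$ away from the deleted bonds.

(iii) Let also $H(\gamma)\subset F$ and put $c(\gamma|G)=e^{-\beta b(\gamma)}w(G-\gamma)/w(G)$. Let $\Delta(e)$ be the trace of the diagonal block of $\Delta$ at $e$. With $\rho(\gamma)=(C\beta^{m/2})^{|\gamma|}e^{-\beta b(\gamma)}$ we have
$$c(\gamma|G)\le\rho(\gamma),\qquad 0\le c(\gamma|F)-c(\gamma|G)\le\rho(\gamma)\sum_{e\in H(\gamma)}\Delta(e).$$
\end{lemma}

\begin{proof}
(i) If $e$ is a bridge, $Z(G)/Z(G-e)$ is a constant. Otherwise it is the mean of $\exp(-\frac12|Da(e)|^2)$ on $G-e$, and we use \eqref{path}.

(ii) The compression $Y_G|_F$ lies between $0$ and $1$, and its range is contained in that of $Y_F$. Thus $0\le\Delta\le1$. For $f$ supported in $F$ we have $\Delta f=D(v_1-v_2)$, where $L_Fv_1=L_Gv_2=D^*f$. Hence $L_F(v_1-v_2)=(L_G-L_F)v_2$, which gives the other claims.

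(iii) By Lemma \ref{heal}(i), distinct components of $H(\gamma)-\gamma$ lie in distinct components of $G-\gamma$. The minimum of $\|Da\|_\gamma^2$ over rigid motions of these components has the form $|TDa|^2$. Here $T$ acts on the strains in $H(\gamma)-\gamma$ and depends only on $\gamma$, and $\|T\|\le C|\gamma|^2$ by \eqref{path}. Let $M=TY_{G-\gamma}T^*$. Integrating first over the relative rigid motions gives $Z(G)=c_\gamma Z(G-\gamma)\det(1+M)^{-1/2}$, with $c_\gamma$ independent of $G$. The same computation shows that the covariance of $TDa$ on $G$ is $TY_GT^*=M(1+M)^{-1}$. Therefore
$$\frac{Z(G-\gamma)}{Z(G)}=c_\gamma^{-1}\det(1-TY_GT^*)^{-1/2},\qquad 1-TY_GT^*\ge c|\gamma|^{-4}.$$
By (ii) the ratio increases when $G$ is replaced by $F$, and its logarithm increases by at most $C|\gamma|^8\sum_{H(\gamma)}\Delta(e)$. It is thus largest for $G=H(\gamma)$. Integrating only over $|a_x|_x\le1$ gives $Z(H(\gamma))\ge c^{|\gamma|}$, and keeping only a spanning forest gives $Z(H(\gamma)-\gamma)\le C^{|\gamma|}$. Finally, deleting $\gamma$ creates at most $|\gamma|$ components.
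\end{proof}

By (i), for every event $\cA$ and every fixed set $S$ of bonds,
\begin{equation}\label{finite}
\mu_G(B\cup S\in\cA)\le C^{|S|}e^{\beta b(S)}\mu_G(B\in\cA,\ S\subset B).
\end{equation}
This remains true if the states of some bonds outside $S$ are prescribed.

A \emph{system} $(G,\cC)$ consists of a finite graph and a set $\cC$ of contours with $H(\gamma)\subset G$. Its states are the compatible families $\sigma\subset\cC$, with weights $e^{-\beta b(\sigma)}w(G-\sigma)$. The sum of the weights is denoted by $\Xi(G,\cC)$. At most $C^j$ contours of size $j$ are adjacent to a given bond. So the sum of $e^{2|\gamma|}\rho(\gamma)$ over these contours is as small as we please if $\beta_0$ is large. Given contours are all present with probability at most $\prod\rho(\gamma)$. Hence for $g\ge0$ we have the Peierls estimate
\begin{equation}\label{peierls}
\EE\exp\sum_{\gamma\in\sigma}g(\gamma)\le\exp\sum_{\gamma\in\cC}\rho(\gamma)(e^{g(\gamma)}-1).
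\end{equation}
Let $c_\sigma(\gamma)=c(\gamma|G-\sigma)$ if $\gamma\in\cC$ is compatible with $\sigma$, and $c_\sigma(\gamma)=0$ otherwise.

\begin{lemma}\label{couple}
Any two systems can be coupled in such a way that
\begin{equation}\label{disagree}
\PP(\gamma\in\sigma\triangle\sigma')\le\EE|c_\sigma(\gamma)-c'_{\sigma'}(\gamma)|\quad\text{for all }\gamma .
\end{equation}
If $G$ and $G'$ differ in $j$ bonds, then $\EE\sum_{\gamma\in\sigma\triangle\sigma'}|\gamma|\le j+2\sum_{\gamma\in\cC\triangle\cC'}|\gamma|\rho(\gamma)$.
\end{lemma}

\begin{proof}
The law of $\sigma$ is reversible for the irreducible chain in which $\gamma$ is born at rate $c_\sigma(\gamma)$ and dies at rate one. Run both chains with common death clocks and with common births at the smaller rate, and take a stationary law of the pair. A disagreement at $\gamma$ is created at rate at most $|c_\sigma(\gamma)-c'_{\sigma'}(\gamma)|$ and removed at rate at least one. This proves \eqref{disagree}.

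Multiply by $|\gamma|$, sum, and call the left side $I$. A contour compatible with just one of $\sigma,\sigma'$ is adjacent to $\sigma\triangle\sigma'$. If $\gamma\in\cC\cap\cC'$ is compatible with both, we compare both rates with the rate on $(G-\sigma)\cap(G'-\sigma')$ by Lemma \ref{gauss}(ii),(iii). For large $\beta_0$ this gives $I\le\frac12(I+j)+\sum_{\cC\triangle\cC'}|\gamma|\rho(\gamma)$.
\end{proof}

\subsection{GSBD functions}

We refer to \cite{DM} for the space $GSBD^p$ and for its slicing and trace properties. We use three further results.

\begin{theorem}\label{gsbd}
(i) {\rm\cite{CC2}} Let $\|e(u_k)\|_{L^p}+\Hd(J_{u_k})$ be bounded. Then a subsequence converges in $X$ to some $u$. The set $A=\{u=\infty\}$ has finite perimeter, $u\chi_{\Omega\setminus A}\in GSBD^p(\Omega)$, and $e(u_k)\rightharpoonup e(u)$ on $\Omega\setminus A$.

(ii) {\rm\cite{CC1,CT}} Let $\cQ$ be a positive definite quadratic form and let $\tau\ge0$ be even and continuous. Every $u\in GSBD^2(\Omega)$ is the limit in measure of functions $u_k\in W^{2,\infty}(\Omega\setminus\Sigma_k)$ with $\limsup\cE(u_k)\le\cE(u)$. Here $\Sigma_k$ is the intersection of $\Omega$ with finitely many $(d-1)$-simplices, and it agrees with $J_{u_k}$ up to an $\Hd$-null set.

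(iii) {\rm\cite[Theorem 1.2]{CCS}} Let $\sB$ be a ball and $v\in GSBD^p(\sB)$. There is $v_\sB\in W^{1,p}(\sB)$ such that $\|e(v_\sB)\|_{L^p}\le C\|e(v)\|_{L^p}$ and $|\{v_\sB\ne v\}|\le C\Hd(J_v)^{d/(d-1)}$, where $C=C(d,p)$.
\end{theorem}

\section{Estimates on a mesoscopic cell}

\subsection{Locality of the free energy}

We call $G$ \emph{$k$-regular} in a region $V$ if there is a height $h$ with the following two properties. All lattice bonds in $V\cap\{|x_d-h|\ge k\}$ belong to $G$. Every site of $V$ whose component has diameter larger than $k$ is joined to $\{|x_d-h|\ge k\}$ by a path in $G$ of diameter at most $3k$. The full lattice is regular. The general case, which allows for a rough horizontal crack, is needed only in Section 6.

\begin{prop}\label{local}
There are $\alpha_0,R_0>0$, and for each system a function $\varphi$ on its sites, defined in a translation covariant way, such that
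$$\log\Xi=\sum_x\varphi(x),\qquad|\varphi|\le C\log\beta,$$
and the following holds. Let $U\subset\Z^d$, $t=\dist(\cdot,U)$ and $R\ge R_0$. Suppose that two systems have the same sites, bonds and admissible contours in $\{t<R\}$, with at most $R^{5d}$ sites there. Suppose that $V=\{0<t<R\}$ is covered by $\cN$ cubes of side $R$, and that $G$ is $k$-regular in $V$ with $k\le R^{\alpha_0}$. Then
$$\sum_{x\in U}|\varphi(x)-\varphi'(x)|\le\cN(\log R)^C\log\beta .$$
\end{prop}

\begin{proof}
Put $\ell=\lceil(\log R)^2\rceil$, $\varrho=R/8\ell^2$, $L=\lfloor\varrho/\ell^3\rfloor$, and $t_j=R/4+jR/2\ell$ for $0\le j\le\ell$. Call a state $\sigma$ \emph{tame} if its contours meeting $\{t<R\}$ have at most $\ell$ bonds.

\emph{Step 1: a Poincar\'e inequality.} Let $\sigma$ be tame. Call a site dust if it lies in the interior of one of these small contours, or in a component of $G$ of diameter at most $k$. Let $Q$ be a lattice cube of side $L$ meeting $\{t_0\le t\le t_\ell\}$. We claim that on a subspace of codimension $2m$
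\begin{equation}\label{poincare}
\sum_{x\in Q\text{ not dust}}|a_x|_x^2\le C\ell^4L^2\|Da\|^2_{(G-\sigma)\cap9Q}.
\end{equation}
By Lemma \ref{heal}(ii) it suffices to treat $\sigma=\emptyset$ without the factor $\ell^4$. Apply \eqref{korn} in at most two cubes of side comparable to $L$ which cover the parts of $2Q$ above $h+k$ and below $h-k$. Join each remaining site to a face of one of these cubes by a path of diameter at most $3k$. By \eqref{path} and the boundary term in \eqref{korn}, these sites contribute at most $Ck^{C_1}L\|Da\|^2$. We choose $\alpha_0=1/2C_1$, so that $k^{C_1}\le L$.

\emph{Step 2: most harmonic fields decay.} Let $F$ be $G-\sigma$ with all bonds deleted which do not lie in $\{t\le t_{j+1}\}$. Let $s\ge0$ and suppose that $(L_F+s)v=0$ in $\{t<t_{j+1}-\varrho\}$. Let $I(r)$ be the sum of $|Dv(e)|^2$ over $e\in F$ and of $s|v_x|_x^2$, both taken in $\{t\le r\}$. Impose \eqref{poincare} on a grid of cubes, which amounts to at most $\cN\ell^C$ linear conditions. Test the equation with $\chi v$, where $\chi$ is a cut-off between the levels $r$ and $r+\varrho$ which is constant on each dust component. This gives
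$$I(r)\le C\ell^2L\varrho^{-1}I(r+2\varrho)\le\tfrac12I(r+2\varrho).$$
After $\ell$ steps we find $I(t_j+\varrho)\le2^{-\ell}I(\infty)$. Note that $2^{-\ell}$ is smaller than any power of $R$.

Let $0\le\Delta\le1$ have range in a space $\mathcal H$, and let $P$ be a coordinate projection with $\|Pf\|^2\le\delta\|f\|^2$ on a subspace of $\mathcal H$ of codimension $n$. By the min-max principle $\operatorname{tr}P\Delta P\le n+\delta\operatorname{rank}P$. For $\Delta=Y_F-Y_{G-\sigma}|_F$ and $s=0$ we obtain from Lemma \ref{gauss}(ii)
\begin{equation}\label{leak}
\sum_{e\subset\{t\le t_j+\varrho\}}\Delta(e)\le\cN\ell^C .
\end{equation}
For $\sigma=\emptyset$ we may also take $\Delta=s((L_F+s)^{-1}-(L_G+s)^{-1})$, whose range consists of solutions $v$ as above. Since $I(\infty)\le(C+s)\|v\|^2$, we get
\begin{equation}\label{resolvent}
\sum_{x\in U}\operatorname{tr}\big((L_F+s)^{-1}-(L_G+s)^{-1}\big)(x,x)\le\cN\ell^Cs^{-1}\quad\text{for }s\ge s_0:=R^{-100d}.
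\end{equation}
All terms are nonnegative, and the sum is also bounded by $CR^{5d}s^{-2}$.

\emph{Step 3: the determinant.} Let $\varsigma_x$ be the trace of the diagonal block at $x$ of the spectral measure of $L_G$, and let $S_x$ be the component of $x$. Gaussian integration gives $\log w(G)=\sum_x\varphi_0(x)$ with
$$\varphi_0(x)=\frac m2\log2\pi+\frac{\psi(S_x)}{|S_x|}-\frac12\int_{(0,C]}\log\lambda\,d\varsigma_x(\lambda).$$
Here $\psi(S)$ accounts for the factor $(\beta/2\pi)^{m/2}$ and for the Gram determinant of the rigid motions of $S$, so $|\psi(S)|\le C\log(\beta|S|)$.

We claim that $\varsigma_x((0,\lambda])\le C\lambda^{1/15}$ for every graph. Let $\lambda$ be small and $n=\lceil\lambda^{-1/5}\rceil$. If $|S_x|<n$, the spectral gap on $S_x$ is at least $cn^{-4}>\lambda$ by \eqref{path}. Otherwise choose a connected set $S\ni x$ of $n$ sites. For $|r|_x=1$ we have $\sum_{y\in S}|r|_y^2\ge cn^{1/3}$. This is clear if $|\nabla r|\ge n^{-1/3}$, and otherwise $|r|\ge\frac14$ within distance $n^{1/3}/4$ of $x$. With \eqref{path} we get $|a_x|_x^2\le Cn^{-1/3}(\|a\|^2+n^4\|Da\|_G^2)$. Applying this on the spectral subspace of $[0,\lambda]$ proves the claim.

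It follows that $|\varphi_0|\le C\log\beta$ and that
$$\int_{(0,C]}\log\lambda\,d\varsigma_x=\operatorname{tr}\log(L_G+s_0)(x,x)-\varsigma_x(\{0\})\log s_0+O(s_0^{1/15}).$$
If $x\in U$ and $S_x$ does not cross $V$, then $\varphi_0(x)=\varphi_0'(x)$. By regularity at most $C\cN$ components cross $V$. For each of them the terms with $\psi$ and $\varsigma_x(\{0\})$ add up to at most $C\log(\beta R)$ on $U$. The remaining terms are compared by integrating \eqref{resolvent} over $s\ge s_0$, for $G$ and for $G'$. Thus $\varphi_0$ satisfies the asserted estimate.

\emph{Step 4: the contours.} Multiply the weight of $\sigma$ by a factor $\theta\in(0,1]$ per contour. Then $\log\Xi=\log w(G)+\sum_\gamma\int_0^1\PP_\theta(\gamma\in\sigma)\,d\theta/\theta$. We define $\varphi$ by adding the term of $\gamma$, which is at most $\rho(\gamma)$, to $\varphi_0$ at the first site of $\gamma$.

Couple the two systems as in Lemma \ref{couple}. All birth rates now carry the factor $\theta$. Let $I_j=\sum|\gamma|\,\PP_\theta(\gamma\in\sigma\triangle\sigma')$, summed over the contours meeting $\{t\le t_j\}$. We estimate $I_j$ by \eqref{disagree}. Contours with more than $\ell$ bonds, and states which are not tame, contribute at most $\theta$ in total by the Peierls bound. For the rest we first delete all bonds outside $\{t\le t_{j+1}\}$ in both graphs. By Lemma \ref{gauss}(iii) and \eqref{leak} this costs at most $\theta\cN\ell^C$. The truncated graphs differ only in contours counted by $I_{j+1}$. So the proof of Lemma \ref{couple} gives
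$$I_j\le\theta(\tfrac12I_{j+1}+\cN\ell^C).$$
As $I_\ell\le CR^{5d}$, we obtain $I_0\le\theta\cN\ell^C$. Integration in $\theta$ finishes the proof.
\end{proof}

\subsection{Decoupling and the surface tension}

\begin{lemma}\label{decouple}
Let $Q$ be a cube of side $n$ and let $G\supset Q^+$ have at most $n^{4d}$ sites. Uniformly in the configurations $B_1$ of the bonds in $Q$ and $B_2$ of the bonds not in $Q^+$,
$$\mu_G(B_1\mid B_2)=\mu_{Q^+}(B_1)\exp O(n^{d-1-\kappa}).$$
\end{lemma}

\begin{proof}
Let $S$ be the set of the remaining bonds and let $W(B_1,B_2)$ be the total weight of all extensions to $S$. If all bonds outside $Q^+$ are broken, the conditional law is $\mu_{Q^+}$. It therefore suffices to show that
\begin{equation}\label{cross}
\log\frac{W(B_1,B_2)W(B_1',B_2')}{W(B_1,B_2')W(B_1',B_2)}=O(n^{d-1-\kappa}).
\end{equation}
Call a contour large if it has more than $(\log n)^2$ bonds. Deleting the $O(n^{d-1})$ bonds which share a site with $S$ but are not in $S$ makes the weight factorize. By Lemma \ref{gauss}(i), the conditional law of $B\cap S$ thus has density at most $n^{Cn^{d-1}}$ with respect to the system of all contours in $S$, on a cube of side $Cn$. By \eqref{peierls}, the large contours of $B\cap S$ have expected total size at most $Cn^{d-1}\log n$.

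Let $R=n^{1-3\kappa}$. There are $cn^{2\kappa}$ disjoint shells $\{|\dist(\cdot,Q)-r|\le3R\}$ well inside $S$. In one of them, for each of the four boundary conditions, the large contours have at most $j=Cn^{d-1-2\kappa}\log n$ bonds with probability at least $\frac12$. Restore these bonds. Afterwards no large contour meets $T=\{|\dist(\cdot,Q)-r|\le2R\}$. This map changes weights by a factor at most $n^{Cj}$ and is at most $n^{Cj}$ to one. We may thus restrict all four sums in \eqref{cross} to configurations in which no large contour meets $T$.

Let $B_{\rm in}$ and $B_{\rm out}$ be the unions of the contours on the two sides of $T$ which do not meet $T$. The restricted sum is
$$\sum_{B_{\rm in},B_{\rm out}}e^{-\beta b(B_{\rm in})-\beta b(B_{\rm out})}\,\Xi(B_{\rm in},B_{\rm out}).$$
Here $\Xi$ belongs to the graph $G-B_{\rm in}-B_{\rm out}$ and to the compatible contours which meet $T$ and are not large. The range of $B_{\rm in}$ depends only on $B_1$, and that of $B_{\rm out}$ only on $B_2$. Apply Proposition \ref{local} to $U=\{\dist(\cdot,Q)\le r\}$ and to its complement. This yields
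$$\Big|\log\frac{\Xi(B_{\rm in},B_{\rm out})\,\Xi(\emptyset,\emptyset)}{\Xi(B_{\rm in},\emptyset)\,\Xi(\emptyset,B_{\rm out})}\Big|\le Cn^{3\kappa(d-1)}(\log n)^C=O(n^{d-1-\kappa}).$$
Up to this error the restricted sum is a product of a function of $B_1$ and a function of $B_2$. This proves \eqref{cross}.
\end{proof}

If $B$ splits $Q$, we label a site of $Q$ by $-$ if it is joined in $Q-B$ to a lower boundary site, and by $+$ otherwise. Bonds in $Q$ between different labels are broken, and the labels of the boundary sites are deterministic.

\begin{proof}[Proof of Theorem \ref{constants}(ii)]
Let $f(Q)=-n^{1-d}\log\mu_{Q^+}(B\text{ splits }Q)$, which is bounded by \eqref{finite}. If $Q'$ has normal $\xi'$ and side $n'\in[n^{3/2},n^3]$, we claim that
\begin{equation}\label{subadd}
f(Q')\le f(Q)+Cn^{-\kappa}+C|\xi-\xi'| .
\end{equation}
We may assume that $|\xi-\xi'|$ is small. Tile space by prisms parallel to $\xi$, aligned with $Q$, whose cross sections have side $n+3n^{1-\kappa}$. In each of them place a lattice translate $Q_i$ of $Q$ with center within distance $C$ of the point where the axis meets the equatorial plane of $Q'$. Keep those with $Q_i^+\subset Q'$. There are at most $(n'/n)^{d-1}$ of them, and the $Q_i^+$ are disjoint. By Lemma \ref{decouple} they are all split with probability at least $\exp(-(n')^{d-1}(f(Q)+Cn^{-\kappa}))$.

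Label the sites outside the $Q_i$ by their side of the equator of $Q'$. The bonds between different labels which lie in no $Q_i$ form a fixed set of at most $C(n^{-\kappa}+|\xi-\xi'|)(n')^{d-1}$ bonds. Breaking them splits $Q'$, so \eqref{subadd} follows from \eqref{finite}.

For $\xi'=\xi$ we iterate along the sides $n,n^{3/2},n^{9/4},\dots$ and obtain \eqref{subadd} for all $n'\ge n^{3/2}$. Hence the limit exists and is Lipschitz. It is even by \eqref{finite}.

Breaking all bonds which cross the equator gives $\tau\le\sum b_\nu|\nu\cdot\xi|+O(1/\beta)$. For the lower bound, Lemma \ref{decouple} allows us to use the system of all contours in a cube of side $Cn$. If $Q$ is split, then by \eqref{reroute} the contours near $\partial Q$ meet $(|\nu\cdot\xi|+o(1))n^{d-1}$ lattice lines of direction $\nu$ in a bond. Apply \eqref{peierls} to these contours with $g(\gamma)=(\beta-C_2\log\beta)b(\gamma)$, where $C_2$ is large and independent of $\beta$. The right side is at most $\exp(n^{d-1})$, and Chebyshev's inequality gives the claim.
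\end{proof}

For finitely many disjoint closed cubes $Q_i\subset\Omega$ with sides $r_i$ and normals $\xi_i$ we conclude that
\begin{equation}\label{product}
\mu_N(B\text{ splits every }NQ_i)=\exp\Big(-\beta N^{d-1}\Big(\sum_i\tau(\xi_i)r_i^{d-1}+o(1)\Big)\Big).
\end{equation}

\subsection{Estimates in the elastic regime}

\begin{lemma}\label{typical}
There are an ergodic measure $\mu$ and sets $\cT_N(M)$ with
$$\lim_{M\to\infty}\limsup_{N\to\infty}N^{1-d}\log\mu_N(B\notin\cT_N(M))=-\infty$$
such that the following holds. If $B\in\cT_N(M)$, then $|\Gamma(B)|\le MN^{d-1}$ and, for all $a$,
\begin{equation}\label{lp}
\sum_{e\notin\Gamma(B)}|D\tilde a(e)|^p\le CN^{d(1-p/2)}E_B(a)^{p/2}.
\end{equation}
Moreover $N^{-d}\sum_{x\in NU}f(B-x)\to|U|\,\mu(f)$ uniformly on $\cT_N(M)$, for every local function $f$ and every coordinate cube $U\subset\Omega$.
\end{lemma}

\begin{proof}
Consider, on a large cube, the system of all contours made of bonds with an end in $N\Omega$. Conditioning all bonds leaving $N\Omega$ to be broken gives $\mu_N$. This event has probability at least $e^{-CN^{d-1}}$, so we may work with the system.

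The bound on $\Gamma(B)$ follows from \eqref{peierls} with $g(\gamma)=|\gamma|$ on large contours. Let $s=10/(2-p)$. With $g(\gamma)=|\gamma|^s(\log N)^{-2s}$ on microcracks we see that their sum $\sum|\gamma|^s$ is at most $CN^d$, except with probability $\exp(-N^d(\log N)^{-2s})$. Now \eqref{lp} follows from Lemma \ref{heal}(ii) and H\"older's inequality.

Tile $\Z^d$ by blocks of side $K$. On each take independently the system of all contours with collar in the block, and average over the translates of the tiling. This defines an ergodic measure $\mu^K$. Let $|f|$ be the sum over $e$ of the oscillation of $f$ in the bond $e$. By Lemma \ref{couple}, the mean of $N^{-d}\sum_{NU}f(B-x)$ differs from $|U|\mu^K(f)$ by at most $C|f|/K+o(1)$. Hence $\mu^K$ converges to a measure $\mu$, and $|\mu(f)-\mu^K(f)|\le C|f|/K$. Apply this to $f_n=|n^{-d}\sum_{[0,n)^d}f(\cdot-x)-\mu^K(f)|$, which satisfies $|f_n|\le|f|$. Letting $n\to\infty$ and then $K\to\infty$ shows that $\mu$ is ergodic.

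For concentration, reveal the bonds one by one, each together with the contour $\gamma$ containing it, if there is one. Every conditional law is again a system. By Lemma \ref{couple} the martingale increments of $\sum_{NU}f(B-x)$ are bounded by $C|f|(1+|\gamma|)$, and they have uniformly bounded conditional exponential moments. A deviation $\eps N^d$ therefore has probability at most $e^{-c(\eps,f)N^d}$. A diagonal choice over countably many $f$, $U$ and $\eps$ defines $\cT_N(M)$.
\end{proof}

The minimum $m_n$, defined in the same way on general boxes, is subadditive and quadratic in $F$. By the ergodic theorem of \cite{AK}, $n^{-d}m_n(F,B)\to\cQ(F)$ for all $F$, both $\mu$-almost surely and in the mean.

\begin{lemma}\label{bulk}
Let $B_N\in\cT_N(M)$ along a sequence $N\to\infty$.

(i) If $E_{B_N}(h_N)\le MN^{d-1}$, then Theorem \ref{gsbd}(i) applies to $u_N(h_N)$. If $u_N(h_N)\to u$, then $\liminf N^{1-d}E_{B_N}(h_N)\ge\int_{\Omega\setminus A}\cQ(e(u))$.

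(ii) Let $u\in W^{2,\infty}(\Omega\setminus\Sigma)$ with $\Sigma$ polyhedral, and let $\eps>0$. There are fields $h$ with $|h_x-N^{1/2}u(x/N)|_x\le C_\eps N^{-1/2}$ such that, for large $N$, the intact bonds not meeting $N\Sigma$ have energy at most $N^{d-1}(\int\cQ(e(u))+\eps)$.
\end{lemma}

\begin{proof}
(i) The bounds on $e(u_N)$ and on the jump set follow from Lemma \ref{typical}. We may assume that $e(u_N)\rightharpoonup\bar e$ in $L^p(\Omega)$. It suffices to show that, for every coordinate cube $U\Subset\Omega$, the rescaled energy in $NU$ is asymptotically at least $|U|\cQ(\bar e_U)$, where $\bar e_U$ is the mean over $U$. The claim then follows by summing over fine partitions.

Let $s_N=N^{1/2}D\tilde h_N$ outside $\Gamma(B_N)$ and $s_N=0$ on $\Gamma(B_N)$. Look at $(B_N,s_N)$ from a uniformly chosen site of $NU$. By \eqref{lp} these laws are tight. A subsequential limit $(B,s)$ is stationary, $B$ has law $\mu$, and $s$ has finite $p$-th moments. Only a vanishing fraction of sites is close to $\Gamma(B_N)$, so $s=Da$ for a field $a$ on $\Z^d$. Let $v$ be its interpolation. By the ergodic theorem, almost surely $e(v)(n\,\cdot)$ converges weakly in $L^p((0,1)^d)$ to a constant random matrix $F$, and the energy per site of the intact bonds converges to a random number $I$. Uniform integrability gives $\EE F=\bar e_U$. By Fatou's lemma $|U|\,\EE I$ is at most the limiting energy in $NU$.

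Since $p>2d/(d+2)$, Korn's inequality and Rellich's theorem give rigid motions $r_n$ such that $\phi=a-a^F-r_n$ satisfies
$$\sum_{x\in[0,n)^d}|\phi_x(x)|^2=o(n^{d+2}),\qquad\sum_{x\in[0,n)^d}|\nabla\phi_x|^2\le\Big(\sum|\nabla\phi_x|^p\Big)^{2/p}=o(n^{d+2}).$$
We use $\chi(\cdot/n)\phi$ as a competitor for $m_n(F,B)$, where $0\le\chi\le1$ is a smooth cut-off. The strain is a convex combination of $Da$ and $Da^F$, up to an error whose squares sum to $o(n^d)$. Letting $n\to\infty$ and $\chi\uparrow1$ gives $\cQ(F)\le I$. We conclude by Jensen's inequality.

(ii) Start from $h_x=N^{1/2}u(x/N)+N^{-1/2}\skw\nabla u(x/N)(\cdot-x)$. Away from $N\Sigma$ we have $N^{1/2}Dh=Da^F+O(1/N)$ with $F=e(u)(x/N)$. On each block of a tiling of side $K$ which avoids $N\Sigma$ and $N\partial\Omega$, add $N^{-1/2}$ times a minimizer for $m_K$. Averaged over the $K^d$ tilings, the resulting energy is at most $N^{d-1}(\int K^{-d}\mu(m_K(e(u),\cdot))+o(1))$ by Lemma \ref{typical}. Take $K$ large and the best tiling.
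\end{proof}

For $u(y)=Fy$ the fields in (ii) satisfy $u_N(h)\to u$, and hence $e(u_N(h))\rightharpoonup F$. By \eqref{lp} we get $|F|^2\le C\cQ(F)$. This completes the proof of Theorem \ref{constants}.

\subsection{Estimates in the fracture regime}

The next lemma is deterministic. It shows that a jump requires a cut.

\begin{lemma}\label{cut}
For $M\ge1$ and $\eps>0$ there is $\eta>0$ such that the following holds for large $n$. Let $Q$ be a cube of side $n$, let $\Gamma$ be a set of at most $Mn^{d-1}$ bonds in $Q$, and let $v$ be the interpolation off $\Gamma$ of a field with $\sum_{e\in Q-\Gamma}|Da(e)|^p\le\eta n^{d-p}$. Suppose that, outside a set of volume $\eta n^d$, we have $|v|\le\eta$ on the lower half of $Q$ and $|v|\ge1$ on the upper half. Then $\Gamma$ together with at most $\eps n^{d-1}$ further bonds splits $Q$.
\end{lemma}

\begin{proof}
We shall choose, in this order, $\Lambda$ and $K$ large and $t$ and $\eta$ small. Constants $C_*$ may depend on $M$, $\Lambda$ and $K$.

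\emph{Step 1: regular points and good balls.} Set $a=0$ outside $Q$ and add to $\Gamma$ the bonds leaving $Q$. Let $J$ be the boundary of the union of the cells containing a bond of $\Gamma$. Let $g(x)$ be the sum of $|Da(e)|$ over the bonds $e\notin\Gamma$ within distance $10d$ of $x$, so that $|e(v)|\le Cg$. The measure $\Hd\llcorner J+\eta^{-1}n^{p-1}g^p\,dx$ has mass at most $CMn^{d-1}$. Consider the centers of the balls of radius $s\ge1$ which have mass larger than $\Lambda s^{d-1}$. By Vitali's lemma they lie in a union $O$ of balls with radii $s_i\ge1$ and $\sum s_i^{d-1}\le CMn^{d-1}/\Lambda$. Call $x\in Q\setminus O$ \emph{regular} if its distance to $\Gamma$ exceeds $10d$.

A ball $\sB=\sB(y,s)$ is \emph{good} if $\Hd(J\cap\sB)\le\theta s^{d-1}$. For small $\theta=\theta(d,p)$, Theorem \ref{gsbd}(iii) then gives
\begin{equation}\label{except}
|\{v_\sB\ne v\}|\le Cs\,\Hd(J\cap\sB)\le2^{-d}|\sB|/100 .
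\end{equation}
Fix a smooth radial mollifier $\vartheta$ supported in the unit ball. Let $r_\sB$ be the rigid motion with value $v_\sB*\vartheta_s(y)$ at $y$ and gradient $\skw\nabla v_\sB*\vartheta_s(y)$. Then $\|v_\sB-r_\sB\|_{L^p(\sB)}\le Cs\|g\|_{L^p(\sB)}$.

For a unit vector $\xi$ let $\operatorname{ch}(y,\xi)$ be the length of the component of $y$ in $(y+\R\xi)\setminus J$. A ball $\sB$ of radius $s$ is \emph{trapped} if $\operatorname{ch}\le2Ks$ on at least half of $\sB\times S^{d-1}$. Every bounded chord contributes one to the line integral of $1/\operatorname{ch}$. Hence
\begin{equation}\label{chords}
\iint\operatorname{ch}(y,\xi)^{-1}\,dy\,d\xi\le C\Hd(J).
\end{equation}

\emph{Step 2: chains.} For regular $x$ we construct good balls of radii $s=1,2,4,\dots$ with centers within distance $(K+2)s$ of $x$. We start with $\sB(x,1)$. Given $\sB=\sB(y,s)$, we stop if $s\ge n$. Otherwise we continue with $\sB(y,2s)$ if this ball is good. If it is bad and $\sB$ is trapped, we stop.

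In the remaining case call a pair of points visible if the segment between them misses $J$. At least a quarter of the pairs $(z,z')$ with $z\in\sB$ and $|z'-z|<Ks$ are visible. Since $x$ is regular, the centers $y'\in\sB(y,(K+2)s)$ of bad balls of radius $2s$ have volume at most $C\theta^{-1}s\Lambda(Ks)^{d-1}$. For large $K$ this is a small fraction of all centers. Averaging over $y'$, we find a good ball $\sB'=\sB(y',2s)$ such that an eighth of $\sB\times\sB'$ is visible. We continue with $\sB'$.

Among the final balls of radius $s$ of all chains, select a maximal family with $s/10d$-separated centers, and call its members \emph{roots}. Append to every chain a root of the same radius with center within distance $s/10d$ of the last center. Roots of equal radius have bounded overlap. Those with $s<n$ are trapped, and there are at most $C_*$ others. By \eqref{chords},
\begin{equation}\label{roots}
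\sum_{\rm roots}s^{d-1}\le C_*n^{d-1}+C\sum_{s\text{ dyadic}}s^{-1}|\{\operatorname{ch}\le2Ks\}|\le C_*n^{d-1}.
\end{equation}

\emph{Step 3: estimates along a chain.} Put
$$[f]_s=\Big(s^{-d}\int_{\sB(x,10Ks)}|f|^p\Big)^{1/p},\qquad\delta_s=s^{1-d}\Hd(J\cap\sB(x,10Ks)).$$
Consecutive balls satisfy
\begin{equation}\label{step}
\|r_\sB-r_{\sB'}\|_{L^\infty(\sB)}\le C_*s[g]_s .
\end{equation}
For overlapping balls this follows from \eqref{except}. In the other case, a tenth of the pairs $(z,z')\in\sB\times\sB'$ are visible and avoid the exceptional sets. For these pairs $(v(z)-v(z'))\cdot(z-z')$ is an integral of $e(v)$ along the segment. Thus
$$(r_\sB(z)-r_{\sB'}(z'))\cdot(z-z')=(r_\sB-r_{\sB'})(z)\cdot(z-z')$$
has mean modulus at most $C_*s^2[g]_s$ over these pairs. A quadratic polynomial is controlled by its mean modulus on a fixed fraction of $\sB\times\sB'$, and \eqref{step} follows.

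Let $r^x$ be the rigid motion of the root of $x$. Regularity gives $[g]_s^p\le C_*\eta n^{1-p}/s$. Summing \eqref{step}, we get for small $\eta$
\begin{equation}\label{value}
|v(x)-r^x(x)|\le C_*\eta^{1/p}\le t .
\end{equation}

For the gradients we need a cancellation. There is a constant coefficient operator $\mathcal D$ of second order such that $\nabla^2\skw\nabla u=\mathcal De(u)$ for all $u$, where $\nabla^2$ is the Laplacian. Let $\Theta=(\nabla^2)^{-1}\mathcal De(v)$, with $e(v)$ the absolutely continuous strain. The Calder\'on--Zygmund inequality gives $\|\Theta\|_p\le C\|g\|_p$. By Newton's theorem $\vartheta_s-\vartheta_{2s}$ is the Laplacian of a smooth function supported in $\sB(0,2s)$. So there is a kernel $k_s$ supported in this ball, with $|k_s|\le Cs^{-d}$, such that
$$\Theta*(\vartheta_s-\vartheta_{2s})=e(v)*k_s,\qquad\skw\nabla u*(\vartheta_s-\vartheta_{2s})=e(u)*k_s\quad\text{for }u\in W^{1,p}.$$
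Put $A(\sB(y,s))=\nabla r_{\sB(y,s)}-\Theta*\vartheta_s(y)$ and $\bar g=g+|\Theta|$. In every step before the root,
\begin{equation}\label{cancel}
|A(\sB)-A(\sB')|\le C_*\delta_s^{1-1/p}[\bar g]_s .
\end{equation}
Indeed, in a concentric step the difference equals $\skw\nabla(v_\sB-v_{\sB'})*\vartheta_s+(e(v_{\sB'})-e(v))*k_s$ at the center. Both integrands vanish outside a set of volume $C\delta_ss^d$. Their $L^p$ norms are at most $C\|g\|_{L^p(\sB')}$, for the first one by Korn's inequality, since $v_\sB=v_{\sB'}$ on half of $\sB$. H\"older's inequality gives \eqref{cancel}. In the other steps $\delta_s\ge\theta$, and \eqref{step} suffices. We conclude that
$$|\nabla v(x)-\nabla r^x|\le C_*\sup_s[\bar g]_s+C_*\sum_{s\le2n}\delta_s^{1-1/p}[\bar g]_s .$$
Integrate over the regular points. For the first term use the weak type maximal inequality. For the second use H\"older's inequality and $\int\delta_s\,dx\le C_*sn^{d-1}$. This gives
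$$\int|\nabla v-\nabla r^x|\,dx\le C_*n^{d(1-1/p)}\|g\|_p\le C_*\eta^{1/p}n^{d-1}.$$

\emph{Step 4: the cut.} By \eqref{value},
$$|\nabla\log(t+|v|)|(x)\le t^{-1}|\nabla v(x)-\nabla r^x|+|\nabla r^x|/|r^x(x)|.$$
The largest singular value of a nonzero skew matrix is at least double. Hence $\int|\nabla r|/|r|\le Cs^{d-1}$ for every nonzero $r\in\mathcal R$ and every ball of radius $s$. By \eqref{roots}, the integral of $|\nabla\log(t+|v|)|$ over the regular points is at most $C_*n^{d-1}$ if $\eta\le t^p$.

Let $f_x$ be the mean of $\log(t+|a_x(\cdot)|)$ over the cell at $x$. Away from $\Gamma$ it differs from the mean of $\log(t+|v|)$ by at most $Cg/t$. Also $f_x=\log(t+|a_x|_x)+O(1)$, so $f$ changes by at most $C+C|Da(e)|/t$ along any bond $e$. We use the latter bound for the $CMn^{d-1}$ bonds close to $\Gamma$. Altogether, the variation of $f$ over the bonds of $Q-\Gamma$ at distance at least $C$ from $O$ is at most $C_*n^{d-1}$.

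Apart from $(C\eta+o(1))n^d$ sites, we have $f\le\log t+C$ on the lower half and $f\ge-C$ on the upper half. By the coarea formula some intermediate sublevel set $U$ has at most
$$\big(C_*/(|\log t|-C)+CM/\Lambda\big)n^{d-1}$$
boundary bonds in $Q-\Gamma$. Among the concentric cubes of side between $(1-\sqrt\eta)n$ and $n-C$, choose one in whose boundary layer $U$ differs from the lower half space in at most $C\sqrt\eta\,n^{d-1}$ sites. Replace $U$ by the half space outside this cube. This adds at most $C\sqrt\eta\,n^{d-1}$ boundary bonds. The edge boundary of the new set splits $Q$, and the choice of the parameters gives the claim.
\end{proof}

\section{Proof of the main theorem}

Given $B$, the field $a$ is a centered Gaussian vector with Cameron--Martin norm
$$\|h\|_B^2=2\beta E_B(h)+N^{-3}\sum_S|h_{x_S}|_0^2 .$$
We first show that its thermal oscillations are macroscopically negligible.

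\begin{lemma}\label{thermal}
The following holds uniformly in $B\in\cT_N(M)$ and $0\le s\le M$.

(i) With conditional probability at least $1-e^{-\beta sN^{d-1}}$ there is a field $h$ such that $E_B(h)\le(s+o(1))N^{d-1}$ and $\dist(u_N(a),u_N(h))=o(1)$.

(ii) If $|h_x|_0\le C N^{1/2}$ for all $x$ and $\delta>0$, then the conditional probability of $\dist(u_N(a),u_N(h))<\delta$ is at least $\exp(-\beta E_B(h)-o(N^{d-1}))$.
\end{lemma}

\begin{proof}
Tile space by dyadic cubes of side $L$, with $L^d$ comparable to $N(\log N)^{3/2}$. A contour $\gamma$ meets at most $C(1+|\gamma|/L)$ cubes. So $\Gamma(B)$ meets at most $CMN^{d-1}(\log N)^{-2}$ of them, and these have volume $o(N^d)$. Let $T(a)=\sum|\tilde a_x|_x^2$, summed over the other cubes in $N\Omega$. If $T(a)\le4N^{d+1/2}$, then $u_N(a)$ is $o(1)$ in measure.

For dyadic $r\le L$, Lemma \ref{heal} and \eqref{korn} give $T\le C(\log N)^8r^2\|\cdot\|_B^2$ on a subspace of codimension $C(N/r)^d$. Diagonalize $T$ with respect to $\|\cdot\|_B$. Apart from the largest $k=C(N/L)^d$ eigenvalues, their sum is at most $N^d(\log N)^C$. All of them are at most $N^C$ by \eqref{path}. Write $a=a'+a''$, where $a'$ is the component along the first $k$ eigenvectors. The two parts are independent. With probability $1-o(1)$ we have $T(a'')\le N^{d+1/2}$ and $\|a'\|_B^2\le2k$. Note that $k\log N=o(N^{d-1})$.

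By the Gaussian isoperimetric inequality \cite{Bor}, the $\|\cdot\|_B$-distance of $a$ from this event exceeds $r$ with probability at most $e^{-r^2/2}$. This gives (i). The symmetric event $\{T(a'')\le N^{d+1/2},\ \|a'\|_B\le N^{-C}\}$ has probability at least $e^{-Ck\log N}$. By the Cameron--Martin formula and Jensen's inequality, a translation by $h$ reduces its probability at most by the factor $\exp(-\frac12\|h\|_B^2)$. Since $\|h\|_B^2\le2\beta E_B(h)+CN^{d-2}$, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Lower bound.} We may replace the value $\infty$ by large constants and then use Theorem \ref{gsbd}(ii). It thus suffices to consider a $\delta$-neighborhood of a function $u\in W^{2,\infty}(\Omega\setminus\Sigma)$ with polyhedral jump set $\Sigma$. Let $\eps>0$. Choose finitely many disjoint closed cubes $Q_i\subset\Omega$ of total volume at most $\eps$, near each of which $\Sigma$ is the equatorial plane, and which cover $\Sigma$ up to area $\eps$. Consider the event that all $NQ_i$ are split and that all bonds within distance $C$ of $N(\Sigma\setminus\bigcup Q_i)$ are broken. By \eqref{product} and \eqref{finite} it has probability at least $\exp(-\beta N^{d-1}(\int_\Sigma\tau+C\eps))$. For large $M$ the same holds for its intersection with $\cT_N(M)$.

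For $B$ in this intersection take $h$ from Lemma \ref{bulk}(ii). In $NQ_i$ redefine $h_x=N^{1/2}u^\pm(x/N)$ according to the label of $x$. Here $u^\pm$ are the Lipschitz extensions, by reflection, of $u$ from the two halves of $Q_i$. All bonds across which $h$ jumps are broken. Hence $E_B(h)\le N^{d-1}(\int\cQ(e(u))+C\eps)$ and $\dist(u_N(h),u)\le C\eps$ for large $N$, with $C$ depending on $u$. Apply Lemma \ref{thermal}(ii) and let $\eps\to0$.

\emph{Local upper bound.} Fix $u\in X$, $M$ and $\eps$. Call $(B,h)$ admissible if $B\in\cT_N(M)$, $E_B(h)\le MN^{d-1}$ and $\dist(u_N(h),u)<2\delta$. By Lemma \ref{thermal}(i), the sets $B\in\cT_N(M)$ without an admissible $h$ contribute at most $e^{-\beta(M-o(1))N^{d-1}}$ to $\PP_N(\dist(u_N,u)<\delta)$. Since $M$ will tend to infinity, we may assume that admissible pairs exist for arbitrarily small $\delta$ and large $N$. By Lemma \ref{bulk}(i) we then have $\cE(u)<\infty$. Moreover, for small $\delta$ and large $N$ all admissible pairs satisfy
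\begin{equation}\label{elastic}
E_B(h)\ge N^{d-1}\Big(\int_{\Omega\setminus A}\cQ(e(u))-\eps\Big).
\end{equation}
It remains to bound the probability that $B$ has an admissible $h$.

Let $M'=CM/\eps$ and let $\eta$ be given by Lemma \ref{cut} for $M'$ and $\eps$. At $\Hd$-a.e.\ point of $J(u)$ there are one-sided approximate limits $u^-\ne u^+$, and we may assume that $u^-$ is finite. Put $\varrho=\min\{1,|u^+-u^-|/2\}$. By the Vitali covering theorem there are finitely many disjoint closed cubes $Q_i\subset\Omega$, centered at such points and oriented by the normals $\xi_i$, with
$$\sum\tau(\xi_i)r_i^{d-1}\ge\int_{J(u)}\tau-\eps,\qquad\sum r_i^{d-1}\le\Hd(J(u))+1 .$$
We take the sides $r_i$ so small that $M'\varrho_i^{-p}r_i^{p-1}\le\eta$, and that $(u-u_i^-)/\varrho_i$ satisfies the hypothesis of Lemma \ref{cut} on the two halves of $Q_i$ with room to spare.

Let $(B,h)$ be admissible. By Lemma \ref{typical}, the inequalities
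$$|\Gamma(B)\cap NQ_i|\le M'(r_iN)^{d-1},\qquad\sum_{e\in NQ_i-\Gamma(B)}|D\tilde h(e)|^p\le M'r_i^{d-1}N^{d-p/2}$$
hold for all $i$ in a set $I$ with $\sum_{i\notin I}r_i^{d-1}\le\eps$. For $i\in I$, small $\delta$ and large $N$, Lemma \ref{cut} applies to the field $(N^{-1/2}\tilde h-u_i^-)/\varrho_i$. So there is a set $T$ of at most $j=C\eps N^{d-1}$ bonds such that $B'=B\cup T$ splits all $NQ_i$ with $i\in I$.

Take $T$ minimal. By \eqref{reroute} it is contained in the union $\Gamma'$ of the contours of $B'$ near $\bigcup N\partial Q_i$. Given $B'$, there are thus at most $\eps^{-j}e^{\eps|\Gamma'|}$ possible sets $T$. As in Lemma \ref{typical}, \eqref{peierls} gives $\mu_N(e^{|\Gamma'|})\le e^{CN^{d-1}}$, with $C$ independent of $\eps$. By Lemma \ref{gauss}(i) and H\"older's inequality, the sets $B$ which belong to a given $I$ have probability at most
$$(C/\eps)^je^{C\eps N^{d-1}}\mu_N(\text{all }NQ_i,\ i\in I,\text{ are split})^{1-\eps}.$$
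The number of sets $I$ does not depend on $N$. Combine this with \eqref{product}, \eqref{elastic} and Lemma \ref{thermal}(i), and let $\eps\to0$ and $M\to\infty$. We obtain
$$\lim_{\delta\to0}\limsup_{N\to\infty}\frac{\log\PP_N(\dist(u_N,u)<\delta)}{\beta N^{d-1}}\le-\cE(u).$$

\emph{Conclusion.} Let $\mathcal K_M$ be the closure of the set of all $u_N(h)$ with $B\in\cT_N(M)$ and $E_B(h)\le2MN^{d-1}$. It is compact by Theorem \ref{gsbd}(i). By Lemmas \ref{typical} and \ref{thermal}(i), $u_N$ lies outside a given neighborhood of $\mathcal K_M$ with probability at most $e^{-c(M)N^{d-1}}$ for large $N$, where $c(M)\to\infty$. Covering $\cA\cap\mathcal K_M$ by finitely many small balls gives the upper bound for closed $\cA$. The two local bounds show that $\cE$ is lower semicontinuous. The lower bound shows that each sublevel set lies in some $\mathcal K_M$.
\end{proof}

\section{Cleavage along crystallographic hyperplanes}

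\subsection{The cost of tilting a crack}

\begin{proof}[Proof of Theorem \ref{cusp}]
We may assume that $i=d$ and $\xi_d\ne0$. Let $Q$ be a cube of side $n$ with center $0$ and normal $\xi$. We use the system of all contours in a concentric coordinate cube of side $C_3n$, on a graph $\Lambda$ which is a cube of side $C_3^2n$, with $C_3$ large. For a contour $\Gamma$ let $\Xi_\Gamma$ and $\varphi_\Gamma$ belong to the graph $\Lambda-\Gamma$ and the contours compatible with $\Gamma$. Then
$$\PP(\Gamma\in\sigma)=e^{-\beta b(\Gamma)}\Xi_\Gamma/\Xi_\emptyset .$$
We shall flatten a tilted crack and compare these probabilities.

\emph{Step 1: tilted cracks.} The bonds within distance $C$ of the relative boundary of the equator form a connected ring, as $d\ge3$. By Lemma \ref{decouple} and \eqref{finite}, with probability $\exp(-\beta(\tau(\xi)+o(1))n^{d-1})$ the cube is split and the ring is broken. Let $\Gamma$ be the contour containing the ring.

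Extend the set of sites labeled $-$ by the lower half space outside $Q$. A finite component of its edge boundary is itself the boundary of a finite set, by the parity argument in Lemma \ref{heal}, and can be removed by changing labels. We obtain a set whose edge boundary lies in $\Gamma$, apart from the bonds outside $Q$ which cross the equatorial plane.

Thus $\Gamma$ contains at least $|\xi_j|n^{d-1}-O(n^{d-2})$ bonds of direction $\e_j$. Moreover, there is a fixed set $P\subset\Z^{d-1}$ of $|\xi_d|n^{d-1}-O(n^{d-2})$ vertical columns such that $\Gamma\cap Q$ separates top from bottom in $P\times\Z$. We take $P$ and its complement connected, with the ring over the complement. Here and below two columns are neighbors if their $\ell^\infty$ distance is one.

\emph{Step 2: walls.} A column is \emph{flat} if it lies in $P$ together with its neighbors, and if the only bonds of $\Gamma$ touching these $3^{d-1}$ columns are vertical, one in each, at a common height. A component of the set of non-flat columns is called a base, and the bonds of $\Gamma$ over a base form a \emph{wall}. One base is infinite, and its wall is called outer.

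In each component of the complement of a base, the columns neighboring the base form a connected set \cite{Ti}. They are flat and therefore have a common height. As $\Gamma$ is connected, a wall $W$ together with the bonds in these columns is a connected set of at most $C|W|$ bonds. In particular, up to vertical translation, at most $C^j$ walls of size $j$ have a given column of $P$ in their base.

Fix an exponent $A\ge4/\alpha_0$, large depending on $d$. We build a collection $\cW$ of walls, starting with the outer one. As long as possible we add a wall $W$ whose base is within distance $(2|W|)^A$ of the base of a wall already chosen, which we call its parent. Let $S$ be the union of the chosen bases, $\Sigma$ the union of the chosen walls, and $\|\cW\|=|\Sigma|$.

For large $C_4$, the sum of $e^{(1-C_4)|W|}$ over the walls within distance $(2|W|)^A$ of a given column is at most one. A wall $W$ has at most $|W|$ columns in $P$. Summing over the generations, beginning with the last, we obtain
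\begin{equation}\label{entropy}
\sum_{\cW}e^{-C_4\|\cW\|}\le1,
\end{equation}
where all walls but the outer one are taken up to vertical translation.

The components $T$ of $\Z^{d-1}\setminus S$ are called \emph{terraces}. A wall not in $\cW$ is much smaller than its distance to $S$, so it encloses no column of $S$. The flat columns of $T$ which are enclosed by no such wall are therefore connected and have a common height $h(T)$. They include all columns of $T$ next to $S$. At horizontal distance $R$ from $S$ the walls have size at most $CR^{1/A}$. Adding the heights of nested walls, we see that there $\Gamma$ stays within $CR^{2/A}$ of the height $h(T)$.

Define $\Gamma'$ by shifting the part of $\Gamma$ over each terrace by $-h(T)\e_d$, and by replacing $\Sigma$ with the set $\Sigma'$ of vertical bonds at height $0$ over $S\cap P$. Then $\Gamma'$ is a contour which separates top from bottom in $P\times\Z$. Going inward from the outer wall, one recovers $\Gamma$ from $\Gamma'$ and $\cW$.

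Every column of $P$ contains a vertical bond of $\Gamma$. Every non-flat column away from the boundary of $P$ is within distance two of a horizontal bond or of a column with two vertical bonds. Hence the gain $Y=b(\Gamma)-b(\Gamma')$ satisfies
\begin{equation}\label{excess}
Y\ge c\|\cW\|-O(n^{d-2}),\qquad Y\ge\sum_{j<d}b_j|\xi_j|n^{d-1}-O(n^{d-2}).
\end{equation}

\emph{Step 3: a covering estimate.} We claim that a ball of radius $R\le Cn$ centered on $\Sigma$ contains at least $cR^{1/A}$ bonds of $\Sigma$. Suppose not. By connectedness, the walls of $\cW$ meeting the ball of radius $R/2$ then have total size at most $cR^{1/A}$, and the outer wall is not among them. Move horizontally away from the center. The heights of the terraces and walls encountered differ by at most a constant times this total size. So every wall of $\cW$ within horizontal distance $R/4$ meets the ball of radius $R/2$. The ancestors of the wall at the center then stay within horizontal distance $C\sum(2|W|)^A<R/4$, if $c$ is small. They never reach the outer wall, which is a contradiction.

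It follows that $\Sigma$, and by projection also $\Sigma'$, can be covered by $C\|\cW\|R^{-1/A}$ balls of radius $R$.

\emph{Step 4: the free energy.} We show that
\begin{equation}\label{flatten}
|\log\Xi_\Gamma-\log\Xi_{\Gamma'}|\le C\|\cW\|\log\beta .
\end{equation}
Partition the lattice into Whitney cubes $U$, of side $R$ comparable to $1+c_0\dist(U,\Sigma)$ with $c_0$ small. By Step 3, errors of size $(\log R)^C\log\beta$ per cube add up to at most $C\|\cW\|\log\beta$. The same holds for the sum of $|\varphi|$ over the cubes with bounded $R$. The sites outside the cube of side $2C_3n$ are treated as a single set $U$.

Let $K$ be the set of sites $(y,t)$ such that $y$ lies in a terrace $T$ and $|t-h(T)|\le\dist(y,S)$. Let $K'$ be its image under the shifts. A column of $S$ next to $T$ contains a bond of $\Sigma$ at height $h(T)$. So on $K$ the distance to $\Sigma$ is comparable to $\dist(y,S)$.

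By Step 2, a large Whitney cube within distance $2R$ of $\Gamma$ is contained in $K$. On the other cubes Proposition \ref{local} compares $\varphi_\Gamma$ with $\varphi_\emptyset$. Therefore
$$\log\Xi_\Gamma-\log\Xi_\emptyset=\sum_{x\in K}(\varphi_\Gamma(x)-\varphi_\emptyset(x))+O(\|\cW\|\log\beta).$$
The same formula holds for $\Gamma'$ and $K'$.

If a large Whitney cube meets $K$, its $2R$-neighborhood lies over a single terrace. There $\Gamma'$ is a translate of $\Gamma$. The graph $\Lambda-\Gamma$ is $k$-regular in this neighborhood with $k=CR^{2/A}\le R^{\alpha_0}$. Indeed, a path of diameter larger than $k$ either leaves the slab containing $\Gamma$ or reaches a flat column, and in both cases it can be continued vertically. So Proposition \ref{local} compares $\varphi_\Gamma(x)$ with $\varphi_{\Gamma'}(x-h(T)\e_d)$, and $\varphi_\emptyset(x)$ with $\varphi_\emptyset(x-h(T)\e_d)$. This proves \eqref{flatten}.

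\emph{Step 5: conclusion.} By \eqref{flatten},
$$\PP(\Gamma\in\sigma)\le e^{-\beta Y+C\|\cW\|\log\beta}\,\PP(\Gamma'\in\sigma).$$
Use the first inequality in \eqref{excess} for a part $CY\log\beta$ of $\beta Y$ and the second one for the rest. Summing with \eqref{entropy} gives
$$e^{-\beta(\tau(\xi)+o(1))n^{d-1}}\le\exp\Big(-(\beta-C\log\beta)\sum_{j<d}b_j|\xi_j|n^{d-1}\Big)\sum_{\Gamma'}\PP(\Gamma'\in\sigma).$$
All $\Gamma'$ contain the bonds at height $0$ over the boundary of $P$, so the events in the last sum are disjoint. Each $\Gamma'$ stays within height $Cn^{2/A}=o(n)$. Cover $P\times\{0\}$, up to a fraction $\eps$, by a fixed number of separated cubes with normal $\e_d$ and side proportional to $n$. After breaking a fixed set of $o(n^{d-1})$ bonds along their lateral faces, every $\Gamma'$ splits all these cubes. By \eqref{finite} and Lemma \ref{decouple}, the last sum is at most
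$$\exp\big(-\beta((1-\eps)\tau(\e_d)|\xi_d|-o(1))n^{d-1}\big).$$
Letting $n\to\infty$ and $\eps\to0$ proves the theorem.
\end{proof}

\subsection{The tension test}

\begin{proof}[Proof of Corollary \ref{cleavage}]
By \eqref{free} we have to minimize $\cE$ on $\cA_\eta$. Replacing the value $\infty$ by a generic constant, we may assume that $u$ is finite. For $y\in\omega$ let $u_y(s)=u(y+s\zeta)\cdot\zeta$. Slicing gives
\begin{equation}\label{slice}
\cE(u)\ge\int_{J(u)}(\tau(\xi_u)-\tau_*|\xi_u\cdot\zeta|)\,d\Hd+\int_\omega\Big(\alpha_*\int_0^l|u_y'|^2\,ds+\tau_*\#J_{u_y}\Big)dy .
\end{equation}
The first integrand is nonnegative. The last bracket is at least $l\alpha_*\lambda^2$ if $u_y$ has no jump, and at least $\tau_*$ otherwise. This proves the lower bound.

For the upper bound there are two competitors. The first is a linear map whose symmetric part is $\lambda$ times the minimizer for $\alpha_*$, with the skew part chosen so that $u\cdot\zeta=\lambda\,y\cdot\zeta$. The second equals $\lambda\min\{y\cdot\zeta,\eta\}\zeta$ on one side of an optimal plane and $\lambda\max\{y\cdot\zeta,l-\eta\}\zeta$ on the other. Their energies are $\Hd(\omega)l\alpha_*\lambda^2$ and $\Hd(\omega)\tau_*+O(\eta)$.

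Now let $i$ be the unique minimizer of $b_j/|\zeta_j|$. By Theorem \ref{constants}(ii), $\tau(\e_i)\to b_i$ as $\beta\to\infty$. For large $\beta$, Theorem \ref{cusp} thus gives
$$\tau(\xi)-\frac{\tau(\e_i)}{|\zeta_i|}|\xi\cdot\zeta|\ge c(\zeta)\sum_{j\ne i}|\xi_j|$$
with $c(\zeta)>0$. Hence $\tau_*=\tau(\e_i)/|\zeta_i|$, and only $\pm\e_i$ are optimal. For the minimizers $u_\eta$ the first integral in \eqref{slice} tends to zero. If $l\alpha_*\lambda^2>\tau_*$, so does the measure of the set of fibers without a jump.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} M.~Akcoglu, U.~Krengel. Ergodic theorems for superadditive processes. J.\ Reine Angew.\ Math.\ 323 (1981).
\bibitem{AFG} R.~Alicandro, M.~Focardi, M.~S.~Gelli. Finite-difference approximation of energies in fracture mechanics. Ann.\ Scuola Norm.\ Sup.\ Pisa 29 (2000).
\bibitem{BK} M.~Biskup, R.~Koteck\'y. Phase coexistence of gradient Gibbs states. Probab.\ Theory Related Fields 139 (2007).
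\bibitem{SWGB} R.~L.~Blumberg Selinger, Z.-G.~Wang, W.~M.~Gelbart, A.~Ben-Shaul. Statistical-thermodynamic approach to fracture. Phys.\ Rev.\ A 43 (1991).
\bibitem{Bo} T.~Bodineau. The Wulff construction in three and more dimensions. Comm.\ Math.\ Phys.\ 207 (1999).
\bibitem{Bor} C.~Borell. The Brunn--Minkowski inequality in Gauss space. Invent.\ Math.\ 30 (1975).
\bibitem{BLO} A.~Braides, A.~Lew, M.~Ortiz. Effective cohesive behavior of layers of interatomic planes. Arch.\ Ration.\ Mech.\ Anal.\ 180 (2006).
\bibitem{BEF} J.~Bricmont, A.~El Mellouki, J.~Fr\"ohlich. Random surfaces in statistical mechanics: roughening, rounding, wetting. J.\ Stat.\ Phys.\ 42 (1986).
\bibitem{BS} A.~Buchel, J.~P.~Sethna. Statistical mechanics of cracks: fluctuations, breakdown, and asymptotics of elastic theory. Phys.\ Rev.\ E 55 (1997).
\bibitem{Bu} S.~Buchholz. Phase transitions for a class of gradient fields. arXiv:1909.03021.
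\bibitem{CCS} F.~Cagnetti, A.~Chambolle, L.~Scardia. Korn and Poincar\'e--Korn inequalities for functions with a small jump set. Math.\ Ann.\ 383 (2022).
\bibitem{CP} R.~Cerf, \'A.~Pisztora. On the Wulff crystal in the Ising model. Ann.\ Probab.\ 28 (2000).
\bibitem{CC1} A.~Chambolle, V.~Crismale. A density result in $GSBD^p$ with applications to the approximation of brittle fracture energies. Arch.\ Ration.\ Mech.\ Anal.\ 232 (2019).
\bibitem{CC2} A.~Chambolle, V.~Crismale. Compactness and lower semicontinuity in $GSBD$. J.\ Eur.\ Math.\ Soc.\ 23 (2021).
\bibitem{CKN} J.~Cheeger, B.~Kleiner, A.~Naor. Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$. Acta Math.\ 207 (2011).
\bibitem{CM} T.~Colding, W.~Minicozzi. Harmonic functions on manifolds. Ann.\ of Math.\ 146 (1997).
\bibitem{CT} G.~Cortesani, R.~Toader. A density result in SBV with respect to non-isotropic energies. Nonlinear Anal.\ 38 (1999).
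\bibitem{DM} G.~Dal Maso. Generalised functions of bounded deformation. J.\ Eur.\ Math.\ Soc.\ 15 (2013).
\bibitem{Do} R.~L.~Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. Theory Probab.\ Appl.\ 17 (1972).
\bibitem{FFG} R.~Fern\'andez, P.~Ferrari, N.~Garcia. Loss network representation of Peierls contours. Ann.\ Probab.\ 29 (2001).
\bibitem{FM} G.~Francfort, J.-J.~Marigo. Revisiting brittle fracture as an energy minimization problem. J.\ Mech.\ Phys.\ Solids 46 (1998).
\bibitem{FS1} M.~Friedrich, B.~Schmidt. An atomistic-to-continuum analysis of crystal cleavage in a two-dimensional model problem. arXiv:1108.3696.
\bibitem{FS2} M.~Friedrich, B.~Schmidt. An analysis of crystal cleavage in the passage from atomistic models to continuum theory. arXiv:1312.7510.
\bibitem{FS3} M.~Friedrich, B.~Schmidt. On a discrete-to-continuum convergence result for a two dimensional brittle material in the small displacement regime. arXiv:1403.0443.
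\bibitem{FSe} M.~Friedrich, J.~Seutter. Atomistic-to-continuum convergence for quasi-static crack growth in brittle materials. Preprint (2024).
\bibitem{FSo} M.~Friedrich, F.~Solombrino. Quasistatic crack growth in 2d-linearized elasticity. arXiv:1604.08338.
\bibitem{GG} G.~Gielis, G.~Grimmett. Rigidity of the interface in percolation and random-cluster models. J.\ Stat.\ Phys.\ 109 (2002).
\bibitem{Gr} A.~A.~Griffith. The phenomena of rupture and flow in solids. Philos.\ Trans.\ Roy.\ Soc.\ London A 221 (1921).
\bibitem{HHR} H.~Herrmann, A.~Hansen, S.~Roux. Fracture of disordered, elastic lattices in two dimensions. Phys.\ Rev.\ B 39 (1989).
\bibitem{JKST} S.~Jansen, W.~K\"onig, B.~Schmidt, F.~Theil. Distribution of cracks in a chain of atoms at low temperature. arXiv:2011.12213.
\bibitem{Ly} R.~Lyons. Asymptotic enumeration of spanning trees. Combin.\ Probab.\ Comput.\ 14 (2005).
\bibitem{Ti} \'A.~Tim\'ar. Boundary-connectivity via graph theory. Proc.\ Amer.\ Math.\ Soc.\ 141 (2013).
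\end{thebibliography}

\end{document}
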